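# Estimation and Inference for Integral Functionals of Convex Functions: Local Benchmarks, Adaptivity, and a Transition at Dimension Eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quadratic functionals, entropies and divergences of a bounded convex function of $d$ variables observed in white noise. For the quadratic functional, the local minimax risk and the optimal length of honest confidence intervals are determined at individual functions, up to constants depending only on $d$ and the confidence level. Both are governed by an effective dimension built from the local moduli of continuity for point evaluation. One estimator and one interval attain them simultaneously at all these functions. The two-point benchmark, which is attainable for the minimizer and the minimum of a univariate convex function, is unattainable here in every dimension.

For every integral functional with a smooth, strongly convex integrand, the minimax rate at sample size $n$ is
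$$n^{-1/2}+n^{-\frac{7d+24}{(d+4)(d+6)}}.$$
Root-$n$ estimation is therefore possible exactly when $d\le 7$. In all higher dimensions the rate is polynomially slower than for functions with two bounded derivatives.

## 1. Introduction

Quadratic functionals, entropies and divergences are classical test cases for nonparametric theory. Their minimax rates under smoothness assumptions go back to Bickel and Ritov (1988), Donoho and Nussbaum (1990) and Birgé and Massart (1995). With $s$ derivatives in $d$ variables, the rate for the quadratic functional is $n^{-1/2}+n^{-4s/(4s+d)}$.

Much less is known when smoothness is replaced by a shape constraint. The usual guide is that a convex function behaves like a function with two derivatives. This is correct for estimating the function itself on a cube. For functionals it predicts the rate $n^{-1/2}+n^{-8/(d+8)}$, which is parametric up to $d=8$.

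Shape constraints also permit a finer question: how hard is the problem at one given function? Cai and Low (2015) and Cai, Low and Xia (2013) answered it for the value of a univariate convex function at a point. Cai, Chen and Zhu (2023) answered it for the minimizer and the minimum. In each case the hardest single alternative determines the answer. The last paper ends by asking for a corresponding theory for the quadratic functional, entropies and divergences.

We give such a theory for the quadratic functional in every dimension, and we determine the minimax rate for the other functionals. Neither the two-derivative guide nor the single alternative gives the right answer.

We observe
$$dY(x)=f(x)\,dx+\varepsilon\,dW(x),\qquad x\in\Omega=[0,1]^d,\tag{1.1}$$
where $W$ is Gaussian white noise and $\varepsilon=n^{-1/2}$. The function $f$ belongs to the class $\mathcal F$ of convex functions from $\Omega$ to $[-1,1]$. For a known $f_0\in\mathcal F$, let
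$$Q(f)=\int_\Omega (f-f_0)^2 .$$
The choice $f_0=0$ gives the usual quadratic functional. Other choices measure lack of fit. General integrands are treated in Section 4.

### 1.1 Function-specific Benchmarks and a New Rate

At an interior point $x$, the one-sided local modulus for point evaluation is
$$\omega(x)=\sup\{g(x)-f(x):\ g\text{ convex},\ \|g-f\|\le\varepsilon\}.$$
Define the *effective dimension* of $f$ by
$$N(\varepsilon;f)=\varepsilon^{-2}\int_\Omega\min\{\omega(x),1\}^2\,dx .\tag{1.2}$$
We will see that $f$ can be estimated with squared error of order $\varepsilon^2N(\varepsilon;f)$. We therefore evaluate procedures on the neighborhood
$$\mathcal N(\varepsilon;f)=\{g\in\mathcal F:\ \|g-f\|^2\le\varepsilon^2N(\varepsilon;f)\}.$$
Let $\mathcal I_\alpha$ be the set of intervals that cover $Q(g)$ with probability at least $1-\alpha$ for every $g\in\mathcal F$. The benchmarks are
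$$R(\varepsilon;f)=\inf_{\hat Q}\sup_{g\in\mathcal N(\varepsilon;f)}\mathbb E_g|\hat Q-Q(g)|,\qquad 
L_\alpha(\varepsilon;f)=\inf_{CI\in\mathcal I_\alpha}\sup_{g\in\mathcal N(\varepsilon;f)}\mathbb E_gL(CI),$$
where $L$ denotes length. We show that, at every convex $f$ with $\|f\|_\infty\le1/2$, both have the order of
$$\psi(\varepsilon;f)=\varepsilon\|f-f_0\|+\varepsilon^2N(\varepsilon;f)^{\gamma},\qquad \gamma=\frac{d+3}{d+6}.\tag{1.3}$$
The worst case of (1.3) has order $\varepsilon+\varepsilon^\beta$, where
$$\beta=\frac{2(7d+24)}{(d+4)(d+6)}.\tag{1.4}$$

The exponent comes from creases. The domain divides into about $N$ cells, and in each cell a convex function may have a crease whose position and direction the data cannot locate. Altering the profile of a crease at relative width $\eta$ changes $Q$ by about $\varepsilon^2\eta^3$. It changes the law of the data only by a chi-square divergence of order $\eta^{d+6}$. Setting $N\eta^{d+6}\asymp1$ leaves an undetectable total change of $\varepsilon^2N^\gamma$.

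### 1.2 Adaptive Procedures

Our procedures first select a convex pilot function and cover the domain by parallelepipeds fitted to its shape. They next measure the curvature on each parallelepiped by a linear statistic, which decides how finely to subdivide. Finally they estimate the squared norm of a piecewise affine projection.

Convexity bounds the bias of this projection in terms of the measured curvatures. The resulting interval is therefore honest over all of $\mathcal F$, even when the pilot is poor. No logarithmic factor is lost in any of the final bounds.

### 1.3 Related Literature

Besides the papers cited above, the smoothness theory includes Laurent (1996), Kerkyacharian and Picard (1996) and Cai and Low (2005). Robins and van der Vaart (2006) use quadratic functionals to build adaptive confidence sets. Under shape constraints, Mukherjee and Sen (2019) prove efficiency of plug-in estimators for a univariate monotone density, and Deng, Han and Sen (2020) treat local parameters of univariate convex functions. Global risks in multivariate convex regression are studied by Han and Wellner (2016) and Kur, Gao, Guntuboyina and Sen (2024). We know of no earlier determination of the rate for integral functionals of multivariate convex functions.

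Several of our tools are borrowed.

- The cells are versions of Macbeath regions, and the covering argument follows Ewald, Larman and Rogers (1970) and Bárány and Larman (1988).
- The water-filling construction is a tilted form of the one in Cai, Chen and Zhu (2023). It is related to the floating functions of Li, Schütt and Werner (2019).
- The two pilot estimators follow ideas of Birgé (2006) and Yatracos (1985).
- The higher-order corrections follow Kerkyacharian and Picard (1996).
- Random signs and fuzzy hypotheses are standard; see Ingster and Suslina (2003) and Tsybakov (2009).

### 1.4 Organization of the Paper

Section 2 describes the effective dimension and evaluates the benchmarks. Section 3 constructs the adaptive procedures. Section 4 treats entropies and divergences, and Section 5 discusses open questions. All proofs are in the Appendix.

### 1.5 Notation

We write $\|\cdot\|$ for the $L_2$ norm, $\|\cdot\|_q$ for the $L_q$ norm and $|A|$ for volume. For a test function $\tau$, put $Y(\tau)=\int\tau\,dY$. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $d$. For general integrands they may also depend on the integrand. Throughout, $\varepsilon$ is smaller than such a constant.

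For symmetric sets, $S\asymp S'$ means $cS\subset S'\subset CS$. For a parallelepiped $P$, the set $tP$ is its dilation about its center.

## 2. Benchmarks and Effective Dimension

### 2.1 Local Moduli and Cells

For interior $x$, let $\Delta_x(v)=f(x+v)+f(x-v)-2f(x)$ and
$$S(x,h)=\{v:\ x\pm v\in\Omega,\ \Delta_x(v)\le h\}.$$
Let $\rho(x)$ be the solution of $\rho^2|S(x,\rho)|=\varepsilon^2$, and put $S_x=S(x,\rho(x))$. We call $x+S_x$ the cell at $x$. Since $\rho(x)^2/\varepsilon^2=1/|S_x|$, part (i) below shows that $N$ counts cells.

**Proposition 2.1.** *For $f,g\in\mathcal F$:*

(i) $\omega(x)\asymp\rho(x)$ *at every interior point;*

(ii) $\log^d(1/\varepsilon)\lesssim N(\varepsilon;f)\lesssim\varepsilon^{-2d/(d+4)}$;

(iii) $N(\varepsilon;g)\lesssim N(\varepsilon;f)+\varepsilon^{-2}\|g-f\|^2$.

**Example 2.1.** If $f$ is affine, then $\rho(x)^2\asymp\varepsilon^2/\prod_i\min(x_i,1-x_i)$ and $N\asymp\log^d(1/\varepsilon)$. If $f(x)=|x|^2/(2d)$, then $|S(x,h)|\lesssim h^{d/2}$. Hence $\rho\gtrsim\varepsilon^{4/(d+4)}$ and $N\asymp\varepsilon^{-2d/(d+4)}$. Both ends of (ii) are attained.

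For a parallelepiped $P$ with $2P\subset\Omega$, we measure curvature by
$$a_P(g)=|P|^{1/2}\Big(\frac1{|2P|}\int_{2P}g-\frac1{|P|}\int_Pg\Big)=\langle g,\kappa_P\rangle .$$
The kernel $\kappa_P$ is supported in $2P$, has norm at most one, and is orthogonal to affine functions.

**Proposition 2.2.** *For each $f\in\mathcal F$ there is a family $\mathcal P(f)$ of $m(f)\asymp N(\varepsilon;f)$ parallelepipeds, and for each integer $k\ge1$ a linear space $\mathcal V_k(f)$ of dimension at most $(d+1)m(f)k^d$, such that for all $g\in\mathcal F$,*
$$\sum_{P\in\mathcal P(f)}a_P(g)^2\lesssim m(f)\varepsilon^2+\|g-f\|^2,\tag{2.1}$$
$$\operatorname{dist}\big(g,\mathcal V_k(f)\big)^2\lesssim k^{-3}\sum_{P\in\mathcal P(f)}a_P(g)^2+\varepsilon^4 .\tag{2.2}$$

### 2.2 The Benchmarks

**Theorem 2.1.** *Let $f\in\mathcal F$ satisfy $\|f\|_\infty\le1/2$, and let $0<\alpha\le0.3$. Then*
$$R(\varepsilon;f)\asymp\psi(\varepsilon;f),\qquad \psi(\varepsilon;f)\lesssim L_\alpha(\varepsilon;f)\lesssim\alpha^{-1}\psi(\varepsilon;f).$$

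The restriction on $\|f\|_\infty$ keeps $f$ away from the bound that defines $\mathcal F$. It is used only for the lower bounds.

**Corollary 2.1.** $\ \inf_{\hat Q}\sup_{f\in\mathcal F}\mathbb E_f|\hat Q-Q(f)|\asymp\varepsilon+\varepsilon^\beta$.

**Remark 2.1.** We have $\beta>1$ for $d\le7$ and $\beta<1$ for $d\ge8$. Also $\beta<16/(d+8)$ for every $d$, and $16/(d+8)$ is the exponent for two derivatives. The new exponent matters even when $d=1$: for $f=f_0=x^2/2$, the local risk has order $\varepsilon^{62/35}$.

### 2.3 Penalty for Super-efficiency

The two-point benchmark of Cai and Low (2015) for our problem is
$$R_2(\varepsilon;g)=\sup_{g'\in\mathcal F}\ \inf_{\hat Q}\ \max_{h\in\{g,g'\}}\mathbb E_h|\hat Q-Q(h)| .$$

**Theorem 2.2.** *Let $\hat Q$ be any estimator.*

(i) *If $f\in\mathcal F$ and $\|f\|_\infty\le1/2$, then $\mathbb E_g|\hat Q-Q(g)|\gtrsim\psi(\varepsilon;g)$ for some $g\in\mathcal N(\varepsilon;f)$.*

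(ii) *If $\|f_0\|_\infty\le1/2$, then for some $g\in\mathcal N(\varepsilon;f_0)$,*
$$\mathbb E_g|\hat Q-Q(g)|\gtrsim N(\varepsilon;f_0)^{d/(2d+12)}\,R_2(\varepsilon;g).$$

Thus $\psi$ cannot be improved throughout any of these neighborhoods. By Proposition 2.1(ii), the factor in part (ii) tends to infinity, so no estimator attains the two-point benchmark.

## 3. Adaptive Procedures and Optimality

### 3.1 The Construction

#### 3.1.1 Sample Splitting

By adding independent Gaussian noise, we turn $Y$ into three independent observations $Y_l,Y_s,Y_e$ of the form (1.1), each with noise level $\sigma=\sqrt3\,\varepsilon$.

#### 3.1.2 Localization

Let $D$ run over the powers of two up to $2\sup_fm(f)$. Let $\mathcal M_D=\{f\in\mathcal F:m(f)\le D\}$, and let $\mathcal S_D$ be a maximal $\varepsilon\sqrt D$-separated subset of $\mathcal M_D$. These sets are finite. For a large constant $\lambda$, choose $(\hat D,\hat f)$ to minimize
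$$\|s\|^2-2Y_l(s)+\lambda\varepsilon^2D\qquad\text{over }D\text{ and }s\in\mathcal S_D .$$
Write $\hat m=m(\hat f)$, so that $\hat m\le\hat D$.

#### 3.1.3 Stopping Rule

Put
$$\hat N=\hat m+\varepsilon^{-2}\sum_{P\in\mathcal P(\hat f)}Y_s(\kappa_P)^2,\qquad \hat k=\big\lceil\hat N^{1/(d+6)}\big\rceil .$$
The subdivision of each parallelepiped stops at $\hat k$ pieces per side.

#### 3.1.4 Estimation and Inference

Let $\Pi$ be the orthogonal projection onto the span of $\mathcal V_{\hat k}(\hat f)$ and $f_0$, and let $p$ be its rank. For a large constant $C_*$, define
$$\hat Q=\|\Pi(Y_e-f_0)\|^2-\sigma^2p,\qquad CI_\alpha=\hat Q\pm\frac{C_*}{\alpha}\big(\varepsilon|\hat Q|^{1/2}+\varepsilon^2\hat N^\gamma\big).\tag{3.1}$$

### 3.2 Statistical Optimality

**Theorem 3.1 (Estimation).** *For all $f,g\in\mathcal F$, the estimator in (3.1) satisfies*
$$\mathbb E_g|\hat Q-Q(g)|\lesssim\varepsilon\|g-f_0\|+\varepsilon^2\big(N(\varepsilon;f)+\varepsilon^{-2}\|g-f\|^2\big)^\gamma .\tag{3.2}$$

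**Theorem 3.2 (Confidence Interval).** *For $0<\alpha<1$ we have $CI_\alpha\in\mathcal I_\alpha$. For all $f,g\in\mathcal F$, the quantity $\alpha\,\mathbb E_gL(CI_\alpha)$ is at most a constant times the right side of (3.2).*

In particular, for every $f\in\mathcal F$, both bounds are $O(\psi(\varepsilon;f))$ uniformly on $\mathcal N(\varepsilon;f)$.

## 4. Entropies and Divergences

Let
$$T(f)=\int_\Omega\varphi(x,f(x))\,dx .$$
We assume that $\varphi$ is measurable and is four times continuously differentiable in its second argument $y\in[-1,1]$. We also assume that $\varphi$ and these derivatives are uniformly bounded, and that $\partial_y^2\varphi\ge c>0$.

After an affine change of the function values, this covers a convex function $u$ with values in a fixed compact subinterval of $(0,\infty)$ and the functionals
$$\int u\log u,\qquad\int u\log\frac u{u_0},\qquad\int(\sqrt u-\sqrt{u_0})^2,\qquad\int\frac{(u-u_0)^2}{u_0}.$$
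Here $u_0$ is known and bounded away from zero and infinity.

### 4.1 Data-driven Procedures

Split $Y$ into four independent copies $Y_0,\dots,Y_3$ with noise level $2\varepsilon$. Set $\delta_2=\varepsilon^{4/(d+4)}$ and $\delta_4=\varepsilon^{4/(d+8)}$.

#### 4.1.1 Localization

For $q=2,4$, take a minimal $\delta_q$-net of $\mathcal F$ in $L_q$, with elements in $\mathcal F$. For each pair $g,g'$ in this net with $\|g-g'\|_q\ge\delta_q$, form the test function
$$\tau=(g-g')^{q-1}/\|g-g'\|_q^{q-1}.$$
Fix a sequence in $\mathcal F$ that is dense in $L_4$, and a large constant $C_1$. Let $\hat f$ be the first member of the sequence such that $|Y_0(\tau)-\langle\hat f,\tau\rangle|\le2C_1\delta_q$ for all these $\tau$ and both values of $q$. If there is none, set $\hat f=0$.

Let $P_1,\dots,P_m$ be the parallelepipeds given by Lemma A.3 for $\hat f$ with $t=t_1$, and let $A$ be their union. Let $K_k$ be the piecewise affine least squares fit with $k$ pieces per side, defined in Section A.3.

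#### 4.1.2 Estimation

Put $w_i(x)=\partial_y^i\varphi(x,\hat f(x))\mathbb 1_A(x)/i!$ and $\hat e_i=K_kY_i-\hat f$. Define
$$\begin{aligned}
\hat I_1&=\langle w_1,Y_1-\hat f\rangle,\\
\hat I_2&=2\langle w_2\hat e_1,Y_2-\hat f\rangle-\int w_2\hat e_1\hat e_2,&&k=\lceil(\delta_2/\varepsilon)^{2/(d+6)}\rceil,\\
\hat I_3&=3\langle w_3\hat e_1\hat e_2,Y_3-\hat f\rangle-2\int w_3\hat e_1\hat e_2\hat e_3,&&k=\lceil(\delta_2/\varepsilon)^{2/(2d+5)}\rceil .
\end{aligned}$$
Let $\hat T$ be $T(\hat f)+\hat I_1+\hat I_2+\hat I_3$, truncated to $[-\sup|\varphi|,\sup|\varphi|]$.

### 4.2 Statistical Optimality

**Theorem 4.1.** *In every dimension,*
$$\inf_{\tilde T}\sup_{f\in\mathcal F}\mathbb E_f|\tilde T-T(f)|\ \asymp\ \sup_{f\in\mathcal F}\mathbb E_f|\hat T-T(f)|\ \asymp\ \varepsilon+\varepsilon^\beta .$$
*For fixed $\alpha\le0.3$, the minimax expected length of an honest $1-\alpha$ interval for $T(f)$ has the same order.*

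## 5. Discussion

For the minimizer and the minimum, the difficulty at $f$ comes from a single cell. For an integral functional, all cells contribute. The hardest hypotheses are then two mixtures, because a random crease hides the perturbation placed on it.

The results have limits. The function-specific theorem concerns the quadratic functional; for general integrands we obtain only the worst-case rate. The pilots search over nets and are not computationally efficient. We have not tracked the dependence of the constants on $d$.

It would be useful to find efficient algorithms and to extend the results to regression and density models. Domains with curved boundary, and entropies of functions that may vanish, could have different exponents.

## Appendix: Proofs

### A.1 Sections and water filling

The function $\Delta_x$ is convex and even, and $\Delta_x(0)=0$. So $S(x,h)$ is convex and symmetric, and
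$$S(x,h)\subset S(x,th)\subset tS(x,h),\qquad t\ge1.\tag{A.1}$$
Thus $h^2|S(x,h)|$ increases continuously from $0$ to $\infty$, and $\rho$ is well defined. Moreover,
$$h^2|S(x,h)|\asymp\varepsilon^2\quad\Longrightarrow\quad h\asymp\rho(x)\ \text{ and }\ S(x,h)\asymp S_x.\tag{A.2}$$

**Lemma A.1.** *There is a constant $\Lambda$ such that $y\in x+\frac12S_x$ implies $\rho(y)\asymp\rho(x)$ and $\Lambda^{-1}S_x\subset S_y\subset\Lambda S_x$.*

*Proof.* Put $h=\rho(x)$ and $y=x+w$. Subtract an affine function so that $f\ge0=f(x)$. Then $f\le h$ on $x+S_x$, and $\Delta_x(w)\le h/2$.

If $v\in\frac12S_x$, then $y\pm v\in x+S_x$, so $\Delta_y(v)\le2h$. If $v\in S(y,h)$, then $x\pm v/2$ is the midpoint of $y\pm v$ and $x-w$. Hence
$$\Delta_x(v/2)\le\tfrac12\big(h+2f(x+w)\big)+f(x-w)\le h.$$
By (A.1), $\frac14S_x\subset S(y,h)\subset2S_x$. Now apply (A.2) at $y$. ∎

Let $\mathcal L$ be the set of affine functions $\ell$ with $\|(\ell-f)_+\|\le\varepsilon$, and put $\bar f=\sup_{\ell\in\mathcal L}\ell$. In the interior of $\Omega$ we have $\bar f=f+\omega$. Indeed, $\max(f,\ell)$ is a competitor in the definition of $\omega$, and a supporting affine function of any competitor belongs to $\mathcal L$.

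Let $|\cdot|_x$ be the Euclidean norm whose unit ball is the John ellipsoid of $S_x$. This ellipsoid lies in $S_x$, and its dilation by $\sqrt d$ contains $S_x$.

**Lemma A.2.** *Let $x$ be interior and $\rho=\rho(x)$. Then $\omega(x)\asymp\rho$. There is an affine $\ell$ with $\ell(x)=\bar f(x)$ such that, for $y\in\Omega$ and $s=|y-x|_x$,*
$$\ell(y)-f(y)\le C\rho-c\rho s,\qquad \bar f(y)\ge\ell(y)+c\rho\min(s^2,s).\tag{A.3}$$

*Proof.* Since $x$ is interior, the set $\{\ell\in\mathcal L:\ell(x)\ge f(x)\}$ is nonempty and compact. Let $\ell$ maximize $\ell(x)$ on it. The function $u=\ell-f$ is concave, and $\|u_+\|=\varepsilon$. Lagrange's rule gives
$$\int a\,u_+=a(x)\int u_+\qquad\text{for every affine }a.\tag{A.4}$$

*The shape of $\{u>0\}$.* Put $E=\{u>0\}$, $H=\sup u$ and $K=E-E$. Let $a$ be affine and nonnegative on $E$. Choose $y_0,y_1\in E$ with $u(y_0)\ge H/2$ and $a(y_1)\ge\frac12\sup_Ea$. On the set $(y_0+y_1+E)/3$ we have $u\ge H/6$ and $a\ge\frac16\sup_Ea$. Therefore
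$$\int u_+\asymp H|E|,\qquad\varepsilon^2\asymp H^2|E|,\qquad a(x)\gtrsim\sup_Ea .$$
Apply the last inequality to $a=\sup_E\langle\xi,\cdot\rangle-\langle\xi,\cdot\rangle$ for all vectors $\xi$. This gives $cK\subset E-x\subset K$. By (A.4) and Jensen's inequality, $u(x)\ge\int u_+^2/\int u_+\gtrsim H$.

Write $\|\cdot\|_K$ for the gauge of $K$. If $\|y-x\|_K>2$, the point of the segment $[x,y]$ at gauge distance $2$ from $x$ lies outside $E$. Concavity then gives $u(y)\le H-\frac12u(x)\|y-x\|_K$. So for all $y\in\Omega$,
$$u(y)\le2H-cH\|y-x\|_K.\tag{A.5}$$

We have $\Delta_x(v)=2u(x)-u(x+v)-u(x-v)$. This shows $cK\subset S(x,2H)$, and with (A.5) it shows $S(x,H)\subset CK$. By (A.1) and (A.2), $H\asymp\rho$ and $K\asymp S_x$. Hence $\omega(x)=u(x)\asymp\rho$, and (A.5) is the first inequality in (A.3).

*Tilting.* Let $\xi$ have norm $t\le t_0$ in the dual of $|\cdot|_x$, and put
$$a(y)=\rho\big(\langle\xi,y-x\rangle-C_2t^2\big).$$
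If $t_0$ is small, the first inequality in (A.3) shows that $u$ and $u+a$ are nonpositive outside an ellipsoid $\{|y-x|_x\le C\}$. If $C_2t_0\le1$, then $|a|\lesssim\rho t$ on that ellipsoid, with a constant independent of $C_2$. There we use $(u+a)_+^2\le(u_++a)^2$. With (A.4) we obtain
$$\|(u+a)_+\|^2\le\varepsilon^2-2C_2t^2\rho\int u_++Ct^2\rho^2|S_x|\le\varepsilon^2+(C-cC_2)t^2\varepsilon^2 .$$
Choose $C_2$ large and then $t_0$ small. It follows that $\ell+a\in\mathcal L$. Therefore
$$\bar f(y)-\ell(y)\ge\rho\sup_{0\le t\le t_0}(ts-C_2t^2)\gtrsim\rho\min(s^2,s).\qquad∎$$

### A.2 Covering and packing by cells

Put $V(x)=\prod_i\min(x_i,1-x_i)$. The box $\{v:x\pm v\in\Omega\}$ has volume $2^dV(x)$, and $\Delta_x\le4$ on it. Hence
$$\min(1,\rho/4)^d\le\frac{\varepsilon^2}{2^dV\rho^2}\le1.\tag{A.6}$$

Let $t_1=C_0\varepsilon^2$ and $t_2=\varepsilon^8$, where the large constant $C_0$ is fixed in Lemma A.4. By (A.6), on $\{V\ge t_1\}$ the function $\rho$ is at most one, and it is as small as we wish when $C_0$ is large. On $\{V<t_1\}$ we have $\rho\gtrsim1$, and hence $\rho^2\asymp\varepsilon^2/V$. For $t\le2^{-d}$,
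$$\int_{V\ge t}\frac{dx}V=\frac{2^d}{d!}\log^d\frac{2^{-d}}t,\qquad|\{V<t\}|\le\sqrt t\int V^{-1/2}\lesssim\sqrt t .$$
Since $\omega\asymp\rho$, it follows that
$$\varepsilon^{-2}\int_{V\ge t}\rho^2\asymp N(\varepsilon;f)\gtrsim\log^d(1/\varepsilon)\qquad\text{for }2^{-d}t_2\le t\le t_1.\tag{A.7}$$
Indeed, $\{V\ge t_1\}$ contributes comparable amounts to the first two quantities, each at least $c\log^d(1/\varepsilon)$. The layer $\{2^{-d}t_2\le V<t_1\}$ contributes at most $C\log^d(1/\varepsilon)$ to either. The remaining set contributes $O(\varepsilon^2)$ to $N$.

Put $r_0=1/(4d(1+\Lambda^2))$. For points $x_j$, write $S_j=S_{x_j}$ and $\rho_j=\rho(x_j)$.

**Lemma A.3.** *Let $t\in\{t_1,t_2\}$. There are $m\asymp N(\varepsilon;f)$ points $x_j\in\{V\ge t\}$, and parallelepipeds $P_j$ centered at them, such that:*

(a) *the sets $x_j+r_0S_j$ are disjoint;*

(b) *the $P_j$ cover $\{V\ge t\}$, with $2P_j\subset x_j+\frac12S_j$ and $|P_j|\asymp|S_j|$;*

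(c) *no point belongs to more than $C$ of the sets $2P_j$.*

*Proof.* Consider any family satisfying (a). On $x_j+\frac12S_j$ we have $\rho^2/\varepsilon^2\asymp1/|S_j|$ by Lemma A.1, and also $V\ge2^{-d}t$. By (A.7), the family has at most $CN$ members. Take a maximal family.

If $V(x)\ge t$, then $x+r_0S_x$ meets some $x_j+r_0S_j$. Lemma A.1, applied at a common point, gives $S_x\subset\Lambda^2S_j$. Hence $x\in x_j+S_j/(4d)$. By John's theorem there is a symmetric parallelepiped $P_j'$ with $P'_j\subset S_j\subset dP'_j$. Then $P_j=x_j+\frac14P_j'$ satisfies (b). The covering property and (A.7) give $m\gtrsim N$.

If $z\in2P_j$, then $S_j\asymp S_z$. So $x_j+r_0S_j$ lies in $z+CS_z$ and has volume at least $c|S_z|$. These sets are disjoint, which proves (c). ∎

Let $\mathbb B$ be the open unit ball. Call $\xi\in C_c^\infty(\mathbb B)$ *admissible* if $|\xi|\le1$ and $\nabla^2\xi\succeq-I$. The next lemma makes room for perturbations in all cells at once, even where $f$ has no curvature.

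**Lemma A.4.** *Take the points of Lemma A.3 with $t=t_1$, and let $J$ be any set of their indices. There are a convex function $G$, disjoint ellipsoids $U_j$ with $|U_j|\asymp|S_j|$, affine bijections $z_j:U_j\to\mathbb B$ for $j\in J$, and a constant $\theta\in(0,1]$, with the following property. Put*
$$\xi^{[j]}=\theta\varepsilon\,(|\mathbb B|/|U_j|)^{1/2}\ \xi\circ z_j,$$
*extended by zero outside $U_j$. For any admissible $\xi_j$, the function $g=G+\sum_{j\in J}\xi_j^{[j]}$ is convex, and*
$$\|g-f\|_\infty\le\tfrac12,\qquad\|g-f\|^2\lesssim|J|\varepsilon^2 .$$

*Proof.* Let $\ell_j$ be given by Lemma A.2 at $x_j$, and put $s_j(y)=|y-x_j|_{x_j}$. Let $\mathsf h(s)=s^2$ for $s\le1$ and $\mathsf h(s)=2s-1$ for $s>1$. For a small constant $c_1$, define the convex functions
$$q_j=\ell_j+c_1\rho_j\big(\mathsf h(s_j)+r_0^2\big),\qquad G=\max\big(f,\max_{j\in J}q_j\big).$$

By the first inequality in (A.3), $q_j-f\le C\rho_j-c\rho_js_j$. Hence $\|(q_j-f)_+\|\lesssim\varepsilon$, and so $\|G-f\|^2\lesssim|J|\varepsilon^2$. Also $0\le G-f\lesssim\max_j\rho_j$. We fix $C_0$ so large that $G-f\le1/4$.

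By the second inequality in (A.3), $q_j\le\bar f$ wherever $s_j\ge r_0$. In particular this holds outside $x_j+r_0S_j$.

The convex function $\bar f-\ell_j$ vanishes at $x_j$. On $x_j+\frac12S_j$ it equals $\omega+(f-\ell_j)$. There $\omega\lesssim\rho_j$ by Lemmas A.1 and A.2. Also, by the first inequality in (A.3),
$$(f-\ell_j)(x_j+v)\le\Delta_{x_j}(v)+(\ell_j-f)(x_j-v)\lesssim\rho_j .$$
Convexity now gives $\bar f-\ell_j\lesssim\rho_js_j$ when $s_j\le1/2$. Therefore $q_j\ge\bar f$ on $U_j=\{s_j<r_1\}$, for a small constant $r_1\le r_0$.

On $U_j$, the function $f$ and all the other $q_i$ are at most $\bar f$. So $G=q_j$ there. In the coordinate $z_j$, it is an affine function plus $c_1r_1^2\rho_j|z_j|^2$.

Finally, $\varepsilon|U_j|^{-1/2}\asymp\rho_j\le1$. For small $\theta$, adding $\xi_j^{[j]}$ keeps the Hessian nonnegative on $U_j$ and changes values by at most $1/4$. The perturbations have compact supports in the disjoint open sets $U_j$, so $g$ is convex. Each perturbation has norm $O(\varepsilon)$. ∎

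### A.3 Proofs of Propositions 2.1 and 2.2

**Lemma A.5.** *Let $2P\subset\Omega$, let $g$ be convex, and put $a=|P|^{-1/2}a_P(g)$. Then $g$, minus a supporting affine function at the center of $P$, lies between $0$ and $Ca$ on $\frac32P$. Let $g_k$ be the least squares fit to $g$ on $P$ by functions affine on each of its $k^d$ congruent pieces. Then*
$$\sup_P|g-g_k|\lesssim a/k,\qquad\int_P(g-g_k)^2\lesssim k^{-3}a_P(g)^2 .$$

*Proof.* By affine invariance, assume $P=[-1,1]^d$ and $g\ge0=g(0)$. Since $g(2z)\ge2g(z)$, the average of $g$ over $2P$ is at most $2a$. For $y\in\frac32P$, the value $g(y)$ is at most the average over $y+\frac12P$, which is $O(a)$. Thus $g$ is $Ca$-Lipschitz on $P$.

On each piece, let $\tilde g$ be a supporting affine function at the center. Then $0\le g-\tilde g\lesssim a/k$, and $\int_P(g-\tilde g)$ is the error of the midpoint rule. For a convex function of one variable, the midpoint error on an interval of length $s$ is at most $s^2/8$ times the increase of the derivative. These increases telescope. Treating one coordinate at a time gives $\int_P(g-\tilde g)\lesssim ak^{-2}$. Hence $\int_P(g-\tilde g)^2\lesssim a^2k^{-3}$.

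The fit $g_k$ is at least as accurate as $\tilde g$ in $L_2$. It is as accurate up to a constant in $L_\infty$, because projection onto affine functions on a cube is bounded in $L_\infty$. ∎

Given a cover from Lemma A.3, define $K_kg$ on $P_j\setminus\bigcup_{i<j}P_i$ to be the fit $g_k$ computed on all of $P_j$. Set $K_kg=0$ outside $\bigcup_jP_j$. The linear operator $K_k$ has rank at most $(d+1)mk^d$. By part (c) of Lemma A.3, its norm on $L_2$ is at most $C$.

On $2P_j$, the function $f$ exceeds a supporting affine function by at most $\rho_j$. Hence
$$a_{P_j}(g)\le|P_j|^{1/2}\rho_j+\|g-f\|_{L_2(2P_j)}.$$
Bounded overlap and the Cauchy–Schwarz inequality give
$$\sum_ja_{P_j}(g)^2\lesssim m\varepsilon^2+\|g-f\|^2,\qquad
\sum_j\frac{a_{P_j}(g)^4}{|P_j|}\lesssim\sum_j\rho_j^4|S_j|+\|g-f\|_4^4.\tag{A.8}$$

*Proof of Proposition 2.2.* Take the cover with $t=t_2$, and let $\mathcal V_k(f)$ be the range of $K_k$. The uncovered volume is $O(\varepsilon^4)$. Now use (A.8) and Lemma A.5. ∎

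We need the following theorem of Guntuboyina and Sen (2013). For $1\le q<\infty$, the convex functions from $\Omega$ to $[-1,1]$ have $L_q$ metric entropy at most $C_{d,q}\delta^{-d/2}$ at all sufficiently small scales $\delta$. By scaling and monotonicity, the same bound holds for functions bounded by $2$ and for all $\delta\lesssim1$.

*Proof of Proposition 2.1.* Part (i) is in Lemma A.2, and the lower bound in (ii) is in (A.7).

Fix a nonzero admissible $\xi$. In Lemma A.4, take each $\xi_j$ to be $0$ or $\xi$. For $|J|\ge8$, the Varshamov–Gilbert lemma gives $2^{|J|/8}$ such functions, any two of which differ in at least $|J|/8$ cells. Their $L_2$ distances are at least $c\varepsilon\sqrt{|J|}$. Using all $m$ cells, the entropy bound gives $m\lesssim(m\varepsilon^2)^{-d/4}$. This is the upper bound in (ii).

We record a second consequence. Let $J=\{j:h\le\rho_j<2h\}$ and $X=|J|h^2\varepsilon^2$. The $L_4$ distances are at least $cX^{1/4}$, so $|J|\lesssim X^{-d/8}$. This also holds when $|J|<8$, because $X\lesssim1$. Multiplying by $h^2\varepsilon^2\le\varepsilon^2$ gives $X\lesssim\varepsilon^{16/(d+8)}$. Since $\varepsilon\le\rho_j\le1$, summing over dyadic $h$ shows that the cover with $t=t_1$ satisfies
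$$\sum_j\rho_j^4|S_j|\lesssim\varepsilon^{16/(d+8)}\log(1/\varepsilon).\tag{A.9}$$

For (iii), take the cover of $f$ with $t=t_2$. Let $x\in P_j$ and $h=C|P_j|^{-1/2}(a_{P_j}(g)+\varepsilon)$ with $C$ large. By Lemma A.5, the section of $g$ at $(x,h)$ contains $\frac12(P_j-x_j)$. So the function $\rho$ associated with $g$ is at most $h$ on $P_j$. Integrate its square over each $P_j$ and apply (A.8). The uncovered set contributes $O(\varepsilon^2)$ to $N(\varepsilon;g)$. ∎

### A.4 Proofs of Theorems 3.1 and 3.2

**Step 1: Counting.** Let $f\in\mathcal M_D$ and $r\ge\varepsilon\sqrt D$. By Proposition 2.2, every $g\in\mathcal F$ with $\|g-f\|\le r$ satisfies
$$\operatorname{dist}(g,\mathcal V_k(f))^2\lesssim(k^{-3}+\varepsilon^2)r^2 .$$
For a large constant $k$, this distance is at most $r/8$, and $\mathcal V_k(f)$ has dimension $O(D)$. So these functions can be covered by $e^{CD}$ sets of diameter at most $r/2$.

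Each such set that meets $\mathcal M_D$ lies in a ball of radius $r/2$ centered in $\mathcal M_D$. Iterating, we find that any ball of radius $2^i\varepsilon\sqrt D$, $i\ge0$, contains at most $e^{C(i+2)D}$ points of $\mathcal S_D$. Summing over dyadic shells, for any $s_0\in L_2$,
$$\sum_{s\in\mathcal S_D}\exp\Big(-\frac{\|s-s_0\|^2}{384\varepsilon^2}\Big)\le e^{C'D}.\tag{A.10}$$

**Step 2: The pilot.** Let $g$ be the true function, and let $f\in\mathcal F$. Choose a power of two $D_0$ with $m(f)\le D_0<2m(f)$. Choose $s_0\in\mathcal S_{D_0}$ within $\varepsilon\sqrt{D_0}$ of $f$. With $W_l$ the white noise in $Y_l$, put
$$\Xi=\max_{D,\ s\in\mathcal S_D}\Big\{2\sigma W_l(s-s_0)-\tfrac14\|s-s_0\|^2-\tfrac12\lambda\varepsilon^2D\Big\}.$$
By the Gaussian moment generating function and (A.10),
$$\mathbb E\,e^{\Xi/(48\varepsilon^2)}\le\sum_De^{C'D-\lambda D/96}\le1$$
when $\lambda$ is large. Hence $\mathbb E\,\Xi\le0$.

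The definition of $\hat f$ and the inequality $\frac14\|\hat f-s_0\|^2\le\frac12\|\hat f-g\|^2+\frac12\|s_0-g\|^2$ give
$$\tfrac12\big(\|\hat f-g\|^2+\lambda\varepsilon^2\hat D\big)\le\tfrac32\|s_0-g\|^2+\lambda\varepsilon^2D_0+\Xi .$$
Therefore
$$\mathbb E_g\big(\|\hat f-g\|^2+\varepsilon^2\hat D\big)\lesssim\varepsilon^2N(\varepsilon;f)+\|g-f\|^2.\tag{A.11}$$

**Step 3: The bias.** Given $Y_l$, write $Y_s(\kappa_P)=a_P(g)+\sigma Z_P$, where $Z_P$ is centered with variance at most one. By (2.1) and (A.11),
$$\mathbb E_g\hat N\lesssim N(\varepsilon;f)+\varepsilon^{-2}\|g-f\|^2.\tag{A.12}$$
Put $U=\hat m^{-1}\sum_PZ_P^2$, so that $\mathbb E(U\mid Y_l)\le1$. Then $\sum_Pa_P(g)^2\lesssim\varepsilon^2(\hat N+\hat mU)$. Since $\hat k^{-3}\le\hat N^{\gamma-1}$ and $\hat N\ge\hat m\ge1$, inequality (2.2) gives
$$b:=\|(I-\Pi)g\|^2\lesssim\varepsilon^2\big(\hat N^\gamma+\hat m^\gamma U\big).\tag{A.13}$$
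The rank of $\Pi$ satisfies $p\lesssim\hat N\hat k^d\lesssim\hat N^{2\gamma}$.

**Step 4: Risk.** The range of $\Pi$ contains $f_0$. So, given $(Y_l,Y_s)$, the estimator $\hat Q$ has mean $q=Q(g)-b\ge0$ and variance $4\sigma^2q+2\sigma^4p$. With (A.13),
$$\mathbb E_g|\hat Q-Q(g)|\lesssim\varepsilon\sqrt{Q(g)}+\varepsilon^2\,\mathbb E_g\hat N^\gamma .$$
Jensen's inequality and (A.12) prove Theorem 3.1.

**Step 5: Coverage and length.** By Markov's and Chebyshev's inequalities, with probability at least $1-\alpha$,
$$U\le2/\alpha\qquad\text{and}\qquad|\hat Q-q|\lesssim\alpha^{-1/2}\big(\varepsilon\sqrt q+\varepsilon^2\hat N^\gamma\big).$$
On this event $q\le2|\hat Q|+C\alpha^{-1}\varepsilon^2\hat N^\gamma$. Substituting this bound and using (A.13),
$$|\hat Q-Q(g)|\lesssim\alpha^{-1}\big(\varepsilon|\hat Q|^{1/2}+\varepsilon^2\hat N^\gamma\big).$$
This proves coverage when $C_*$ is large. Step 4 gives $\mathbb E_g|\hat Q|\lesssim Q(g)+\varepsilon^2\mathbb E_g\hat N^\gamma$. The length bound follows from Jensen's inequality and (A.12). ∎

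### A.5 Proofs of Theorems 2.1 and 2.2 and Corollary 2.1

**Lemma A.6.** *Let $\pi_0,\pi_1$ be priors on $\mathcal G\subset\mathcal F$ whose mixture laws are within total variation distance $0.1$. Suppose a functional $F$ satisfies $\pi_0(F\le q)\ge0.9$ and $\pi_1(F\ge q+w)\ge0.9$. Then every estimator of $F$ has maximal risk at least $w/6$ on $\mathcal G$. Every interval with coverage at least $0.7$ on $\mathcal G$ has maximal expected length at least $w/10$ there.*

*Proof.* The test that compares the estimator with $q+w/2$ has total error at least $0.9$. So under the two priors, the probabilities of an estimation error of at least $w/2$ add up to at least $0.7$. This gives the first claim.

Under the first mixture, the lower endpoint of the interval is at most $q$ with probability at least $0.6$. The upper endpoint is at least $q+w$ with probability at least $0.6$ under the second mixture, and hence at least $0.5$ under the first. Both events occur with probability at least $0.1$. ∎

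We now construct the random creases. Fix a nonzero $\Gamma\in C_c^\infty(-1,1)$, scaled so that its $d$th derivative $\phi=\Gamma^{(d)}$ satisfies $|\phi''(s)|\le(1+s^2)^{-3/2}$. Fix $\chi\in C_c^\infty(\mathbb B)$ equal to a positive constant on $\frac12\mathbb B$. Let $0<\eta\le1/8$. Draw $u$ uniformly from the unit sphere and, independently, $t$ uniformly from $[-\frac14,\frac14]$. Put
$$s(z)=\frac{\langle u,z\rangle-t}{\eta},\qquad\xi=\chi\,\eta\sqrt{1+s^2},\qquad\zeta=\chi\,\eta\,\phi(s).$$

Each of $\xi$ and $\xi\pm\zeta$ has the form $\chi(z)F(\langle u,z\rangle)$, where $F$ is convex and $F,F'$ are bounded on $[-1,1]$ uniformly in $\eta$. Its Hessian is $\chi F''uu^\top$ plus bounded terms. After multiplying $\chi$ by a small constant, all three functions are admissible. Moreover $\|\zeta\|^2\asymp\eta^3$.

**Lemma A.7.** *Consider unit white noise on $\mathbb B$. Let $\mathbb P_0$ be the law of the observation with random drift $\theta\xi$. Let $\mathbb P_1$ be its law with drift $\theta(\xi\pm\zeta)$, where the sign is uniform and independent. Then $\chi^2(\mathbb P_1\|\mathbb P_0)\lesssim\eta^{d+6}$.*

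*Proof.* Primes denote an independent copy. Put $\vartheta=(1-\langle u,u'\rangle^2)^{1/2}$ and $w=\min(1,\eta/\vartheta)^d$. We have $\mathbb P(\vartheta\le r)\lesssim r^{d-1}$. When $d=1$, we have $\vartheta=0$ and $w=1$.

If $\vartheta>0$, choose a unit vector $v\perp u'$ with $\langle v,u\rangle=\vartheta$. Then $\partial_v^d\,\Gamma(s)=(\vartheta/\eta)^d\phi(s)$, while any function of $\langle u',z\rangle$ is constant along $v$. The slab $\{|s|\le1\}\cap\mathbb B$ has volume $O(\eta)$. Using this fact directly, and again after $d$ integrations by parts along $v$, we get
$$\Big|\int\chi^2\,\phi(s)\,F(\langle u',z\rangle)\,dz\Big|\lesssim\eta\,w\,\sup_{[-1,1]}|F| .$$
Hence $|\langle\zeta,\xi'\rangle|\lesssim\eta^2w$ and $|\langle\zeta,\zeta'\rangle|\lesssim\eta^3w$.

The second inner product vanishes unless the two slabs meet in $\mathbb B$. This requires $\min_\pm|t\pm t'|\le2\eta+\sqrt2\,\vartheta$, which has probability $O(\eta+\vartheta)$ given $u,u'$. Summing over dyadic ranges of $\vartheta/\eta$,
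$$\mathbb E\langle\zeta,\zeta'\rangle^2\lesssim\eta^6\,\mathbb E\,w^2(\eta+\vartheta)\lesssim\eta^{d+6},\qquad
\mathbb E\langle\zeta,\xi'\rangle^4\lesssim\eta^8\,\mathbb E\,w^4\lesssim\eta^{d+7}.\tag{A.14}$$

Let $p_0,p_1$ be the densities of $\mathbb P_0,\mathbb P_1$ with respect to the law $\nu$ with drift $\theta\,\mathbb E\xi$. Put $a=\theta(\xi-\mathbb E\xi)$. Since $\mathbb Ea=0$, Jensen's inequality gives $p_0\ge\exp(-\mathbb E\|a\|^2/2)\gtrsim1$. So it suffices to bound $\int(p_1-p_0)^2d\nu$.

Write $x=\theta\langle\zeta,a'\rangle$, $x'=\theta\langle\zeta',a\rangle$ and $y=\theta^2\langle\zeta,\zeta'\rangle$. The Gaussian formula for products of likelihood ratios, averaged over the two signs, gives
$$\begin{aligned}
\int(p_1-p_0)^2d\nu=\mathbb E\,e^{\langle a,a'\rangle}\big[&(\cosh x-1)(\cosh x'-1)+\cosh x\cosh x'\,(\cosh y-1)\\
&+\sinh x\,\sinh x'\,\sinh y\big].
\end{aligned}$$
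All the inner products are bounded, so this is at most $C\,\mathbb E(x^4+x'^4+y^2)$. By Jensen's inequality, $\mathbb Ex^4\lesssim\mathbb E\langle\zeta,\xi'\rangle^4$. Now apply (A.14). ∎

*Proof of Theorem 2.1.* The upper bounds follow from Theorems 3.1 and 3.2. For the lower bounds, write $N=N(\varepsilon;f)$. By (A.7), $N$ is large.

Apply Lemma A.4 to a set $J$ of $\lfloor cN\rfloor$ cells, and take $\eta=cN^{-1/(d+6)}$. Draw independent creases $(\xi_j,\zeta_j)$ and independent uniform signs. Let $\pi_0$ and $\pi_1$ be the laws of
$$G+\sum_{j\in J}\xi_j^{[j]}\qquad\text{and}\qquad G+\sum_{j\in J}(\xi_j\pm\zeta_j)^{[j]} .$$
For small $c$, both priors are supported on $\mathcal N(\varepsilon;f)$.

Subtract $G$ from the observation and rescale each $U_j$ to $\mathbb B$. The cells become independent copies of the experiment in Lemma A.7, and the data outside the cells have the same law under both priors. The chi-square divergence between the mixtures is thus at most $(1+C\eta^{d+6})^{|J|}-1$. For small $c$, their total variation distance is at most $0.1$.

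Because the signs are symmetric,
$$\mathbb E_{\pi_1}Q-\mathbb E_{\pi_0}Q=|J|\theta^2\varepsilon^2\,\mathbb E\|\zeta\|^2\asymp\varepsilon^2N^\gamma .$$
Under either prior, $Q$ is a constant plus independent terms, one for each cell. The $j$th term is bounded by $C(\varepsilon\|G-f_0\|_{L_2(U_j)}+\varepsilon^2)$. Hence the standard deviation of $Q$ is at most $C(\varepsilon\|f-f_0\|+\varepsilon^2\sqrt N)$.

Suppose first that $\|f-f_0\|\le c'\varepsilon N^\gamma$ for a small constant $c'$. Since $\gamma>1/2$, the standard deviations are at most one tenth of the difference of the means. Chebyshev's inequality and Lemma A.6 give lower bounds of order $\varepsilon^2N^\gamma\asymp\psi(\varepsilon;f)$.

Otherwise $\|f-f_0\|\ge\varepsilon$. Put
$$g=f+\frac{\varepsilon\,(f_0-f)}{4\|f_0-f\|}\in\mathcal N(\varepsilon;f).$$
The laws under $f$ and $g$ are within total variation distance $0.1$, and $Q(f)-Q(g)\ge\varepsilon\|f-f_0\|/4\gtrsim\psi(\varepsilon;f)$. Apply Lemma A.6 to the two point masses. ∎

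*Proof of Corollary 2.1.* We have $2-2d\gamma/(d+4)=\beta$. The upper bound follows from Theorem 3.1 and Proposition 2.1(ii). For the lower bound, apply Theorem 2.1 to $|x|^2/(2d)$ and to the constants $\pm1/2$. One of these constants is at distance at least $1/2$ from $f_0$. ∎

*Proof of Theorem 2.2.* By Proposition 2.1(iii), $\psi(\varepsilon;g)\lesssim\psi(\varepsilon;f)$ on $\mathcal N(\varepsilon;f)$. So (i) follows from Theorem 2.1.

If $\|g'-g\|=t\varepsilon$, then $|Q(g')-Q(g)|\le2t\varepsilon\|g-f_0\|+t^2\varepsilon^2$. The likelihood ratio test between $g$ and $g'$ errs with probability at most $e^{-t^2/8}$. Hence $R_2(\varepsilon;g)\lesssim\varepsilon\|g-f_0\|+\varepsilon^2$. On $\mathcal N(\varepsilon;f_0)$ this is at most $C\varepsilon^2N(\varepsilon;f_0)^{1/2}$. Part (ii) follows from Theorem 2.1 and $\gamma-\frac12=d/(2d+12)$. ∎

### A.6 Proof of Theorem 4.1

**Step 1: The pilot.** Each test function $\tau$ has norm one in the dual of $L_q$. Its $L_2$ norm equals $1$ when $q=2$. When $q=4$, it is at most $\|g-g'\|_\infty/\|g-g'\|_4\le2/\delta_4$. In both cases
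$$\varepsilon\|\tau\|\,\delta_q^{-d/4}\lesssim\delta_q .$$
There are at most $\exp(C\delta_q^{-d/2})$ test functions. For large $C_1$, with probability $1-O(\varepsilon)$, we therefore have $|Y_0(\tau)-\langle f,\tau\rangle|\le C_1\delta_q$ for all of them.

On this event the constraints defining $\hat f$ are feasible, and $|\langle\hat f-f,\tau\rangle|\le3C_1\delta_q$. Let $g,g'$ be net points within $\delta_q$ of $\hat f$ and $f$, respectively. Either $\|g-g'\|_q<\delta_q$, or $\|g-g'\|_q=\langle g-g',\tau\rangle\le(2+3C_1)\delta_q$. Thus $e=f-\hat f$ satisfies
$$\|e\|\lesssim\delta_2,\qquad\|e\|_4\lesssim\delta_4 .$$
The complementary event adds $O(\varepsilon)$ to the risk, because $\hat T$ is truncated. From now on we condition on $Y_0$ in the good event.

**Step 2: Approximation and noise.** Taylor's formula gives
$$T(f)-T(\hat f)=\sum_{i=1}^3\int w_ie^i+O\big(\delta_4^4+|\Omega\setminus A|\big).$$
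Here $|\Omega\setminus A|\lesssim\sqrt{t_1}\lesssim\varepsilon$, and $\delta_4^4\le\varepsilon^\beta$ by Remark 2.1.

In the rest of the upper bound, norms are taken over $A$. Put $\bar e=K_kf-\hat f$ and $H=\delta_4\log^{1/4}(1/\varepsilon)$. Proposition 2.1(ii) gives $m\varepsilon^2\lesssim\delta_2^2$. By Lemma A.5, (A.8) and (A.9),
$$\|e-\bar e\|\lesssim\delta_2k^{-3/2},\qquad\|e-\bar e\|_4\lesssim Hk^{-1}.$$
We have $\hat e_i=\bar e+2\varepsilon K_kW_i$, where $W_i$ is the white noise in $Y_i$. On $P_j\setminus\bigcup_{l<j}P_l$, the noise term is Gaussian with variance at most $C\varepsilon^2k^d/|P_j|\asymp k^d\rho_j^2$. Consequently
$$\mathbb E\|\hat e_i\|^2\lesssim k^d\delta_2^2,\qquad\mathbb E\|\hat e_i\|_4^4\lesssim k^{2d}H^4.\tag{A.15}$$

**Step 3: The corrections.** By independence, $\hat I_1$ is unbiased for $\int w_1e$, and
$$\int w_2e^2-\mathbb E\hat I_2=\int w_2(e-\bar e)^2,\qquad\int w_3e^3-\mathbb E\hat I_3=\int w_3(e-\bar e)^2(e+2\bar e).$$
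By Hölder's inequality, these biases are $O(\delta_2^2k^{-3})$ and $O(\delta_2H^2k^{-5/2})$.

To bound the fluctuations, replace the random factors in $\hat I_i$ by their means one at a time. This writes $\hat I_i-\mathbb E\hat I_i$ as a bounded linear combination of terms $\varepsilon W_l(h)$ and $\varepsilon W_l(K_k^*h)$. In each term, $h$ is independent of $W_l$ and equals $w_i$ times a product of $i-1$ factors taken from $e,\bar e,\hat e_1,\hat e_2,\hat e_3$. The adjoint $K_k^*$ is bounded on $L_2$. By (A.15), the standard deviations of $\hat I_1,\hat I_2,\hat I_3$ are therefore
$$O(\varepsilon),\qquad O(\varepsilon\delta_2k^{d/2}),\qquad O(\varepsilon H^2k^d).$$

With the stated choices of $k$, the error of $\hat I_2$ is $O(\varepsilon^\beta)$. The error of $\hat I_3$ is $O(\varepsilon^{\beta'}\log^{1/2}(1/\varepsilon))$, where
$$\beta'=\frac8{d+8}+\frac4{d+4}+\frac{5d}{(d+4)(2d+5)}.$$
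Direct calculation gives
$$\beta'-\beta=\frac d{d+4}\Big(\frac4{d+8}+\frac{5/2}{d+5/2}-\frac6{d+6}\Big).$$
By the Cauchy–Schwarz inequality, the first two terms in parentheses add up to at least $6.5/(d+6)$. So $\beta'>\beta$, and the risk of $\hat T$ is $O(\varepsilon+\varepsilon^\beta)$. By Markov's inequality, an interval centered at $\hat T$ with length $C\alpha^{-1}(\varepsilon+\varepsilon^\beta)$ is honest.

**Step 4: Lower bound.** The restriction of $T$ to constant functions is strongly convex. Its derivative therefore has constant sign and absolute value at least $c$ on $[\frac12,1]$ or on $[-1,-\frac12]$. Lemma A.6, applied to two constants in that interval differing by $\varepsilon/4$, gives a lower bound of order $\varepsilon$. This settles $d\le7$.

For $d\ge8$, use the priors from the proof of Theorem 2.1 at $f=|x|^2/(2d)$. Strong convexity gives
$$\tfrac12\varphi(x,y+z)+\tfrac12\varphi(x,y-z)-\varphi(x,y)\ge cz^2 .$$
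Hence $\mathbb E_{\pi_1}T-\mathbb E_{\pi_0}T\gtrsim\varepsilon^2N^\gamma\asymp\varepsilon^\beta$. The perturbation in the $j$th cell changes $T$ by $O(\varepsilon|U_j|^{1/2})$. Since the $U_j$ are disjoint subsets of $\Omega$, the standard deviation of $T$ under either prior is $O(\varepsilon)$. This is $o(\varepsilon^\beta)$ because $\beta<1$. Chebyshev's inequality and Lemma A.6 complete the proof. ∎
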